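# Wandering Domains and Stable Growth of Sobolev Norms for a Hamiltonian Wave Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an autonomous semilinear wave equation on the round 3-sphere whose flow is global and has wandering domains. The potential is smooth, nonnegative and of polynomial growth. For an explicit open set of data, the energy norm stays bounded while the $H^2\times H^1$ norm tends to infinity at a double exponential rate. This set contains all large multiples of every datum outside two hyperplanes. The conclusion persists when the mass or the nonlinearity is perturbed.

**Contents**

1. Introduction and statement of the Theorem
2. The nonlinearity and global existence
3. Transmission of a pulse
4. Escape to infinity

## 1. Introduction and statement of the Theorem

We study real solutions of the wave equation on the unit sphere $\mathbb S^3$:

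$$
\begin{cases}
u_{tt}-\Delta u+u+\partial_uF(x,u)+g(x,u)=0,\\
(u,u_t)|_{t=0}=(u_0,u_1).
\end{cases}\tag{1.1}
$$

The potential $F\ge0$ will be constructed. The function $g$ is an arbitrary smooth perturbation satisfying

$$
|g|+|\nabla_xg|\le\tfrac12(1+|u|),\qquad |\partial_ug|\le\tfrac12.\tag{1.2}
$$

Write $\mathcal H^s=H^s\times H^{s-1}$, $\vec u=(u,u_t)$ and $G(x,u)=\int_0^ug(x,v)\,dv$. The Hamiltonian

$$
E=\int_{\mathbb S^3}\Big\{\tfrac12\big(u_t^2+|\nabla u|^2+u^2\big)+F(x,u)+G(x,u)\Big\}\,dx
$$

is conserved and controls the $\mathcal H^1$ norm.

In finite dimensions, a coercive Hamiltonian forces every open set to return to itself. For a PDE, the higher Sobolev norms offer a way to escape, and Bourgain [Bo2] asked whether they can be unbounded and how fast they can grow. We address the stability of this phenomenon:

*Can a semilinear wave or Schrödinger equation on a closed manifold, with coercive energy and a global flow, have an open set of data for which the Sobolev norms tend to infinity? Can it have a wandering domain?*

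A wandering domain is a nonempty open set $V$ with $\Phi^t(V)\cap V=\emptyset$ for all large $|t|$, where $\Phi^t$ is the flow. The answer to both questions is yes.

**Theorem.** *Fix $p\in\mathbb S^3$. There exist constants $B_0,c_*,C_*>0$ and a smooth function $F:\mathbb S^3\times\mathbb R\to[0,\infty)$, even in $u$, zero for $|u|\le1$, with all derivatives of polynomial growth, such that the following holds for every $g$ satisfying (1.2). Put $B=\max(2,\|(u_0,u_1)\|_{\mathcal H^2})$.*

*(i) The problem (1.1) is globally well posed in $\mathcal H^s$ for every integer $s\ge2$, and*

$$
\|\vec u(t)\|_{\mathcal H^1}\le C_*B,\qquad \|\vec u(t)\|_{\mathcal H^2}\le B^{\,C_*e^{C_*|t|}}.
$$

*(ii) For every datum in the open set*

$$
\mathcal U=\big\{(u_0,u_1)\in\mathcal H^2:\ B>B_0,\ \ |u_0(p)|>B^{2/3},\ \ |u_0(-p)|>B^{2/3}\big\}
$$

*and every $t\in\mathbb R$,*

$$
\|\vec u(t)\|_{\mathcal H^2}\ge B^{\,c_*e^{2|t|}}.\tag{1.3}
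$$

*Remark.* The potential is built for this purpose. It depends on $x$, its growth is energy supercritical, and it is not monotone in $|u|$. The Theorem does not decide the question for pure power nonlinearities, nor in the topology of $\mathcal H^1$. On the other hand, the mechanism needs no tuning of frequencies: by (1.2), the same $F$ and $\mathcal U$ work with any mass term $mu$, $\frac12\le m\le\frac32$.

Unbounded orbits were first obtained for specially designed equations [Bo1], see also [H]. For the defocusing cubic Schrödinger equation on $\mathbb T^2$, arbitrarily large finite growth was proved in [CKSTT]. Chen recently constructed solutions whose norms tend to infinity [C1], and announced polynomial growth along a sequence of times [C2]. He also obtained exponential growth for the half-wave equation [C3]. These results concern specially selected data. For the cubic Szegő equation, unbounded orbits are Baire generic, but quasi-periodic orbits are dense [GG1], so there is no wandering domain. The open sets in [CGIS, LMMT] give a prescribed finite amount of growth.

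Open sets of escaping data are known for the Szegő equation with damping [GG2]. Wandering neighborhoods are known for the two-dimensional Euler equation, where they come from the twisting of particle paths [N, DEJ]. To our knowledge, the Theorem gives the first example in the setting of the question above. Moreover, escape is the typical behavior of large data.

**Corollary.** *Let $F$ and $g$ be as in the Theorem.*

*(a) Every nonempty bounded open subset of $\mathcal U$ is a wandering domain. Every invariant Borel probability measure on $\mathcal H^2$ gives $\mathcal U$ measure zero.*

*(b) If $u_0(p)u_0(-p)\ne0$, then $\mu(u_0,u_1)\in\mathcal U$ for all large $\mu$. In particular, let $(u_0,u_1)$ have a nondegenerate Gaussian law on $\mathcal H^2$. Then (1.3) holds for the datum $\mu(u_0,u_1)$ with probability tending to $1$ as $\mu\to\infty$.*

*Proof.* The right side of (1.3) tends to infinity uniformly on $\mathcal U$. This gives the first assertion of (a), and the Poincaré recurrence theorem gives the second. Part (b) holds because $\mu^{2/3}=o(\mu)$. $\square$

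*A sketch of the proof*

We take $F=\sum F_n$. The stage $F_n$ acts only where $|u|\ge a_n/4$, with $a_n\to\infty$. It is supported in tiny balls, near $p$ for odd $n$ and near $-p$ for even $n$. Since consecutive stages are far apart, only finitely many can be activated in bounded time. This gives global existence, in section 2.

Each ball contains nested layers, which raise an incident field of size $a_n$ to size about $a_{n+1}^2$ near the center. There the field trips a much smaller switch, which emits a sharp pulse. At time $\pi$ later, the pulse refocuses at the antipode and activates stage $n+1$. This step is proved in section 3 and iterated in section 4.

Two points make the argument valid on an open set. First, we never follow the radiation left by the earlier stages. Energy conservation bounds its Hölder norm, so it is nearly constant on the scale of the current stage. Second, a single switch may fail to respond sharply if the field retreats just after reaching its threshold. We therefore use many thresholds and select, by the pigeonhole principle, one that is crossed quickly.

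Designing a nonlinearity as a sequence of abrupt transfers is an idea of Tao, who used it to prove finite time blowup [T1, T2]. Pointwise estimates based on the positivity of the three-dimensional wave kernel go back to Jörgens [J].

## 2. The nonlinearity and global existence

*Linear estimates*

Let $d$ be the geodesic distance and $D(z,r)$ the closed ball of radius $r$ about $z$. For a source $S$, extended by zero to $t<0$, let $\mathcal DS$ solve $v_{tt}-\Delta v+v=S$ with zero data.

On harmonics of degree $l$, the operator $\sqrt{1-\Delta}$ equals $l+1$, and the spherical mean at radius $t$ equals $\sin((l+1)t)/((l+1)\sin t)$. Hence, with $d=d(x,w)$,

$$
\mathcal DS(t,x)=\sum_{k\ge0}\int_{\mathbb S^3}\frac{S(t-2\pi k-d,w)-S(t-2\pi(k+1)+d,w)}{4\pi\sin d}\,dw.\tag{2.1}
$$

Define the positive operators

$$
\mathcal KS(t,x)=\int\frac{S(t-d,w)}{4\pi\sin d}\,dw,\qquad \mathcal Pm(x)=\int\frac{m(w)}{4\pi\sin d}\,dw .
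$$

Note that $\mathcal Pm(-x)=\mathcal Pm(x)$. If $|S(t,x)|\le m(x)$ and $S=0$ for $t<t'$, then for $t\ge t'$,

$$
|\mathcal KS|\le\mathcal Pm,\qquad|\mathcal DS|\le(2+t-t')\,\mathcal Pm.\tag{2.2}
$$

We also use the energy estimate

$$
\|(\mathcal DS,\partial_t\mathcal DS)(t)\|_{\mathcal H^2}\le\int_0^t\|S(\sigma)\|_{H^1}\,d\sigma.\tag{2.3}
$$

Let $[v]$ denote the Hölder seminorm of order $\frac12$ in $(t,x)$. Morrey's inequality and Agmon's inequality $\|w\|_\infty^2\le C\|w\|_{H^1}\|w\|_{H^2}$ give, on any time interval,

$$
\|v\|_\infty+[v]\le C\sup_t\|\vec v(t)\|_{\mathcal H^2}.\tag{2.4}
$$

Fix $0\le\chi_0\in C_c^\infty((\frac12,1))$ with $\int s\chi_0(s)\,ds=1$, and put

$$
\chi_{z,r}(x)=r^{-2}\chi_0\big(d(x,z)/r\big).
$$

We write $d(x,\pm z)=\min\{d(x,z),d(x,-z)\}$.

**Lemma 2.1.** *There is $C_0$ such that, for all sufficiently small $r$,*

$$
\mathcal P\chi_{z,r}(x)\le\min\Big(2,\frac{C_0r}{d(x,\pm z)}\Big),\qquad 0.99\le\mathcal P\chi_{z,r}\le1.01\ \text{ on }D(z,r/2).
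$$

*Proof.* In $\mathbb R^3$, with $z=0$, Newton's theorem gives the potential $\int\chi_0(s)s^2/\max(s,|x|/r)\,ds$. It equals $1$ for $|x|\le r/2$ and is at most $\min(1,r/|x|)$. In normal coordinates on a fixed small ball about $z$, the measure $dw/\sin d$ differs from its Euclidean counterpart by a factor in $[0.99,1.01]$. The antipodal ball is covered by symmetry. Outside these two balls the kernel is bounded, and $\int\chi_{z,r}\le Cr$. $\square$

*The parameters*

Fix $\kappa\in(0,\frac1{100}]$ with $80(1+C_0)\kappa\le\frac1{10}$. Then fix $\beta\ge\max\big(300,\,3\log4/\log(1+\kappa)\big)$. Let $a_1$ be a sufficiently large number, and set

$$
a_{n+1}=a_n^{2000},\qquad\delta_n=a_{n+1}^{-\beta},\qquad\text{so that}\quad\delta_{n+1}=\delta_n^{2000}.
$$

Constants denoted by $C$ are independent of $n$ and $a_1$. We may assume $\sum\delta_n\le\frac1{100}$.

Let $J_n$ be the least integer with $a_n(1+\kappa)^{J_n}\ge a_{n+1}^2$. Dropping the index $n$ when the stage is fixed, put

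$$
b_j=a_n(1+\kappa)^j,\qquad r_j=4^{-j}\delta\quad(0\le j\le J),\qquad A=A_n=b_J,
$$

$$
N=\lceil\delta^{-30}\rceil,\qquad\eta=1/N,\qquad\lambda=\delta^{100},\qquad\rho=\delta^{200}.
$$

By the choice of $\beta$,

$$
a_{n+1}^2\le A\le2a_{n+1}^2\le\delta^{-1/100},\qquad r_J\ge\delta^2.\tag{2.5}
$$

We define finite sets $Z_n$ of *sites*, starting from $Z_1=\{p\}$. For each $z\in Z_n$, choose points $y_1,\dots,y_N$ on a geodesic ray from $z$, with $d(z,y_i)=(i-1)\lambda/N$. Let $Y_n$ be the set of all these points, and put $Z_{n+1}=-Y_n$. By induction:

- $Z_n$ has at most $\delta_n^{-1/10}$ points, at mutual distances at least $\delta_n^{1/10}$;
- $Y_n$ has at most $\delta_n^{-31}$ points, at mutual distances at least $\delta_n^{131}$;
- $(-1)^{n-1}p\in Z_n$, and $X_n:=\bigcup_{z\in Z_n}D(z,\delta_n)\subset D\big((-1)^{n-1}p,\frac1{10}\big)$.

*Layers and switches*

Fix a smooth odd function $\varphi$ which, on $[0,\infty)$, is supported in $[\frac14,6]$ and satisfies

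$$
-40\le\varphi\le1,\qquad\varphi=1\text{ on }[\tfrac12,5],\qquad\varphi\ge0\text{ on }[\tfrac12,\infty),\qquad\int_0^v\varphi\le0\ \text{ for all }v\ge0 .
$$

For $z\in Z_n$ and $0\le j<J$, define the *layer*

$$
h_{z,j}(x,v)=\kappa b_j\,\chi_{z,r_j}(x)\,\varphi(v/b_j).
$$

Let $\zeta:\mathbb R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,\frac18]$ and $\zeta=1$ on $[\frac14,\infty)$. Let $\theta=\theta_n$ be smooth, with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$, $|\theta^{(k)}|\le C_k\eta^{-k}$, and

$$
0\le\theta'\le100,\qquad\theta(v)\ge\min\big(100(v-\eta),\tfrac12\big).\tag{2.6}
$$

For $y=y_i\in Y_n$, set $\ell_i=A/2+6i\eta\kappa A$. Define the *switch* $h_y$ to be odd in $v$, with

$$
h_y(x,v)=\kappa A\,\chi_{y,\rho}(x)\Big[\theta\Big(\frac{v-\ell_i}{\kappa A}+\mathcal P\chi_{y,\rho}(x)\Big)-1\Big]\zeta(v/A)\qquad(v\ge0).\tag{2.7}
$$

The function $\mathcal P\chi_{y,\rho}$ is smooth, with $k$-th derivatives $O(\rho^{-k})$, because $\mathcal P$ commutes with rotations. For $v\ge0$ we have $h_y\le0$, and $h_y=0$ when $v\ge A$.

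The layers and switches of stage $n$ have disjoint supports in $x$, all contained in $X_n$. Let $h_n$ be their sum, and define

$$
F_n(x,u)=-\int_0^uh_n(x,v)\,dv,\qquad F=\sum_{n\ge1}F_n.
$$

Each $F_n$ is nonnegative and even in $u$, and it vanishes for $|u|\le a_n/4$. The sum is therefore locally finite and $F$ is smooth. Each derivative of $F_n$ is bounded by a fixed power of $\delta_n^{-1}=a_n^{2000\beta}$, and $a_n\le4|u|$ on its support. So all derivatives of $F$ have polynomial growth.

Put $m_n=\sup_v|h_n|$ and $m_y=\sup_v|h_y|$. For a site $z$, let $m^z$ be the restriction of $m_n$ to $D(z,\delta)$.

**Lemma 2.2.** *At stage $n$ the following hold.*

*(a) $\|h_n\|_{C^1}\le\delta^{-601}$, and the sum of the layers has $C^1$ norm at most $\delta^{-7}$. Also $\int\sup_uF_n\,dx\le\delta^{1/2}$.*

*(b) The sum of $\mathcal Pm^z(x)$ over the $z\in Z_n$ with $d(x,\pm z)\ge\frac12\delta^{1/10}$ is at most $\delta^{1/2}$.*

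*(c) The sum of $\mathcal Pm_y(x)$ over the $y\in Y_n$ with $d(x,\pm y)\ge\frac12\delta^{131}$ is at most $\kappa A\delta^{37}$.*

*(d) $\mathcal Pm_n\le CA$ everywhere.*

*Proof.* The $C^1$ norms of a switch and of a layer are at most $CA\rho^{-3}$ and $CAr_J^{-3}$ respectively. The integral in (a) is at most $C\delta^{-1/10}A^2(\delta+N\rho)$. Thus (2.5) gives (a).

Since $\sum_{j<J}\kappa b_j\le A$, Lemma 2.1 bounds the sum in (b) by $C\delta^{-1/5}A(\delta+N\rho)$. It bounds the sum in (c) by $2C_0\kappa A\,\delta^{-31}\rho\,\delta^{-131}$.

For a given $x$, at most one site is omitted in (b) and at most one switch in (c). The layers of that site contribute at most $80A$, and that switch at most $2\kappa A$. This proves (d). $\square$

*Global existence*

For integers $s\ge2$, the space $H^s(\mathbb S^3)$ is an algebra. So (1.1) is locally well posed in $\mathcal H^s$, and a solution continues as long as $\|u\|_\infty$ stays bounded. By (1.2), $|G|\le\frac38u^2+\frac12$. Conservation of energy, $F\ge0$ and Lemma 2.2(a) then give

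$$
\|\vec u(t)\|_{\mathcal H^1}\le CB.\tag{2.8}
$$

By time reversal, it suffices to consider $t\ge0$. Let $S_n=h_n(x,u)$ for $t\ge0$, and define $S_{z,j}$ and $S_y$ in the same way. Let $u_{\rm lin}$ be the linear solution with data $(u_0,u_1)$. The *field incident on stage $n$* is

$$
e_n=u_{\rm lin}-\mathcal D[g(x,u)]+\sum_{l<n}\mathcal DS_l,\qquad\text{so that}\qquad u=e_n+\sum_{l\ge n}\mathcal DS_l.\tag{2.9}
$$

From (1.2) and (2.8),

$$
\|g(x,u)\|_{H^1}\le CB,\qquad\|S_l\|_{H^1}\le CB\|h_l\|_{C^1}.\tag{2.10}
$$

Hence $|e_1|\le CB(1+t)$. Adding the bounds from (2.2), (2.5) and Lemma 2.2(d), we obtain

$$
|e_n(t,x)|\le C(1+t)(B+a_n^2).\tag{2.11}
$$

**Proposition 2.3.** *There is $C_1$ such that every solution exists on $[-1,1]$ and satisfies $\|\vec u(t)\|_{\mathcal H^2}\le B^{C_1}$ there.*

*Proof.* Let $n$ be the least index with $a_n\ge B$. We claim that $S_m=0$ for all $m>n$, as long as the solution exists in $[0,1]$. This holds at $t=0$. Suppose it holds up to time $t\le1$, and let $m>n$.

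The distance from $X_{m-1}$ to $X_m$ exceeds $1$, so $\mathcal DS_{m-1}(t)=0$ on $X_m$. By (2.9) and (2.11),

$$
|u(t)|=|e_{m-1}(t)|\le Ca_{m-1}^2\le a_m/8\qquad\text{on }X_m.
$$

Stage $m$ acts only where $|u|\ge a_m/4$, and only finitely many stages can act on a compact interval of existence. The claim follows by continuity.

Now (2.3), (2.10) and Lemma 2.2(a) give $\|\vec u(t)\|_{\mathcal H^2}\le CB\delta_n^{-602}$. By the minimality of $n$, this is bounded by a fixed power of $B$. $\square$

Iterating Proposition 2.3 and using (2.8) proves part (i) of the Theorem.

## 3. Transmission of a pulse

We now show that a large incident field at one stage produces a large incident field at the next.

**Proposition 3.1.** *Let $u$ be a solution with $B\le A_n$. Let $z\in Z_n$ and $0\le t'\le\tau$. Suppose that $I=[t',\tau+5\delta_n]$ has length at most $5$ and lies in $[0,(n+1)\pi]$. Assume that*

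- *(H1) $S_n=0$ for $t<t'$;*
- *(H2) $u=e_n+\mathcal DS_n$ on $I\times X_n$;*
- *(H3) $|e_n(t',z)|\le A_n/4$ and $|e_n(\tau,z)|\ge a_n$.*

*Then there are $z'\in Z_{n+1}$ and $\tau'\in I+\pi$ such that $|e_{n+1}(\tau',z')|\ge a_{n+1}$.*

*Proof.* Since every $h_l$ is odd in $v$, we may assume that $\alpha:=e_n(\tau,z)\ge a_n$. Let

$$
e^*=e_n+\sum_{\tilde z\in Z_n}\sum_{j<J}\mathcal DS_{\tilde z,j},\qquad\text{so that}\qquad e_{n+1}=e^*+\sum_{y\in Y_n}\mathcal DS_y.\tag{3.1}
$$

We have $B\le\delta^{-1/100}$ and $\sum_{l<n}\|h_l\|_{C^1}\le\delta^{-602/2000}$. Hence (2.3), (2.4), (2.10) and Lemma 2.2(a) give

$$
[e_n]\le\delta^{-1/3},\qquad[e^*]\le\delta^{-10}\qquad\text{on }[0,(n+2)\pi]\times\mathbb S^3.\tag{3.2}
$$

Also $|I|+\operatorname{diam}X_n<2\pi$. So, by (H1) and (2.1), the operators $\mathcal D$ and $\mathcal K$ agree on $I\times X_n$ when applied to any source of stage $n$.

**(i) Amplification.** We prove that

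$$
e^*(\tau+4\delta,z)\ge0.9A.\tag{3.3}
$$

For $0\le j\le J$, put

$$
U_j=e_n+\sum_{i<j}\mathcal KS_{z,i},\qquad Q_j=\Big[\tau+2\sum_{i<j}r_i,\ \tau+4\delta\Big]\times D(z,r_j).
$$

These cylinders are nonempty and nested. By (3.2), $|e_n-\alpha|\le1$ on $Q_0$.

Consider a point of $Q_j$ in the support of layer $j$. By Lemma 2.1, the layers $i\ge j$ contribute at most $80(1+C_0)\kappa b_j\le b_j/10$ to $u$ there. By Lemma 2.2(b) and (c), the other sites and the switches contribute at most $1$. Thus

$$
|u-U_j|\le b_j/5\qquad\text{at such points}.\tag{3.4}
$$

Let $j_0$ be the least $j\le J$ with $b_j\ge\alpha/2$, or $j_0=J$ if there is none. In either case $b_{j_0}\le\alpha$. We show by induction that, on $Q_j$,

$$
0\le S_{z,j}\le\kappa b_j\chi_{z,r_j},\qquad\text{with equality on the right if }j\ge j_0.\tag{3.5}
$$

Assume (3.5) for all $i<j$. The values of $\mathcal KS_{z,i}$ on $Q_j$ involve only the values of $S_{z,i}$ on $Q_i$. Since $\kappa b_i=b_{i+1}-b_i$, Lemma 2.1 gives

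$$
0.98\,b_j\le\alpha-1+0.99\,(b_j-b_{j_0})_+\le U_j\le\alpha+1+2b_j\qquad\text{on }Q_j.\tag{3.6}
$$

By (3.4), on layer $j$ we then have $u\ge b_j/2$. If $j\ge j_0$, we also have $u\le5b_j$. This proves (3.5) for $j$.

Finally, (3.6) with $j=J$ and Lemma 2.2(b) give (3.3).

**(ii) Choice of the switch.** Put

$$
f(t)=\frac{e^*(t,z)-A/2}{\kappa A}.
$$

By (H1), (H3) and (3.3), $f(t')\le-25$ and $f(\tau+4\delta)\ge40$. For $1\le i\le N+1$, let $s_i$ be the first time in $I$ at which $f=(6i-3)\eta$. These times are increasing. So there is $i\le N$ with $s_{i+1}-s_i\le5/N$.

Fix this $i$. Write $s=s_i$, $s'=s_{i+1}$ and $\ell=\ell_i$. Let $y=y_i$ be the corresponding point attached to $z$, and write

$$
D=D(y,\rho),\qquad\chi=\chi_{y,\rho},\qquad\psi=\mathcal P\chi.
$$

By (3.2), $[s-\lambda,s'+\lambda]\subset I$. On $I\times D$, define

$$
\varepsilon=\frac{u-\mathcal KS_y-\ell}{\kappa A}.
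$$

From (H2), (3.1), (3.2) and Lemma 2.2(c),

$$
|\varepsilon(t,x)-f(t)+6i\eta|\le\delta^{-10}(2\lambda)^{1/2}+\delta^{37}\le\eta/2 .
$$

Using (3.2) again, we obtain, for all $x\in D$,

$$
\varepsilon\le-2\eta\ \text{ on }[t',s],\qquad\varepsilon\ge2\eta\ \text{ on }[s',s'+\lambda],\qquad|\varepsilon|\le\delta^4\ \text{ on }[s-\lambda,s'+\lambda].\tag{3.7}
$$

Moreover $\varepsilon\le-20$ for $t\le t'+\lambda$, and $\varepsilon$ oscillates by less than $1$ on any cylinder $[t-2\rho,t]\times D$ contained in $I\times D$.

**(iii) The equation of the switch.** On $I\times D$, let

$$
\Theta=\theta\Big(\frac{u-\ell}{\kappa A}+\psi\Big),\qquad W=\mathcal K[\chi\Theta],
$$

with $\Theta=0$ for $t<t'$. Then $0\le W\le\psi\le2$ and $|\mathcal KS_y|\le2\kappa A$.

Wherever $\varepsilon\ge-5$, we have $u\ge\ell-7\kappa A\ge A/4$. There (2.7) becomes

$$
S_y=\kappa A\chi(\Theta-1).\tag{3.8}
$$

We claim that

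$$
\Theta=\theta(\varepsilon+W)\qquad\text{on }I\times D.\tag{3.9}
$$

If $\varepsilon(t,x)\le-4$, both sides vanish. Otherwise (3.8) holds on $[t-2\rho,t]\times D$. Then $\mathcal KS_y=\kappa A(W-\psi)$ at $(t,x)$, and (3.9) follows.

As long as $\Theta$ has vanished at all earlier times, $W=0$. So (3.7), (3.9) and continuity give

$$
\Theta=0\qquad\text{for }t\le s.\tag{3.10}
$$

Write $r=d(w,y)$ and $d\nu=\chi(w)\,dw/(4\pi\sin r)$. This measure is supported in $\rho/2\le r\le\rho$, and its mass lies in $[0.99,1.01]$. For $x\in D$,

$$
\frac{\chi(w)\,dw}{4\pi\sin d(x,w)}\ge\frac14\,d\nu(w).\tag{3.11}
$$

Let $\mu_k$ be the infimum of $\Theta$ on $[s'+2k\rho,s'+\lambda]\times D$. By (2.6), (3.7), (3.9) and (3.11),

$$
\mu_0\ge\eta,\qquad\mu_{k+1}\ge\min(20\mu_k,\tfrac12).
$$

Since $\rho\log N\ll\lambda$, it follows that

$$
\Theta\ge\tfrac12\qquad\text{on }[s'+\lambda/4,\,s'+\lambda]\times D.\tag{3.12}
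$$

**(iv) The transition is sharp.** For a time $t$ and a time interval $L$, define

$$
q(t)=\frac1\rho\int\!\!\int_{t-r}^{t+r}\Theta(\sigma,w)\,d\sigma\,d\nu(w),\qquad M(L)=\frac1\rho\int_L\!\int\Theta\,d\nu\,d\sigma.
$$

The function $q$ is $C^1$, takes values in $[0,3]$, and satisfies

$$
M([t-\rho/2,t+\rho/2])\le q(t)\le M([t-\rho,t+\rho]).\tag{3.13}
$$

Fix $q_0=10^{-6}/(1+\|\chi_0\|_\infty)$. By (3.10) and (3.12), there is a first time $T$ with $q(T)=q_0$, and $T\in[s-\rho,s'+\lambda/2]$. We claim that

$$
\max_{[T,T+3\rho]}q>2q_0.\tag{3.14}
$$

Suppose not. By (3.13), $M(L)\le8q_0$ for every interval $L\subset(-\infty,T+3\rho]$ of length $4\rho$.

We first convert this into a pointwise bound. Fix distinct $x,w\in D$, at distance $d$. Parametrize a third point $w'$ by $d_1=d(x,w')$, $d_2=d(w',w)$ and the angle $\phi$ around the geodesic through $x$ and $w$. The spherical law of cosines gives

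$$
dw'=\frac{\sin d_1\sin d_2}{\sin d}\,dd_1\,dd_2\,d\phi.
$$

For $w'\in D$ we have $d_1+d_2\le4\rho$. When $d_1+d_2$ is fixed, $d_1$ ranges over an interval of length at most $d$. Since $d/\sin d\le2$ and $\chi\,dw\le4\pi\rho\,d\nu$, we find

$$
\mathcal K[\chi W](t,x)\le\frac{\|\chi_0\|_\infty}{4\pi\rho^2}\int_{t-4\rho}^t\!\int\chi\Theta\,dw\,d\sigma\le\|\chi_0\|_\infty M([t-4\rho,t]).
$$

Let $L_0=[T-\rho,T+3\rho]$. On $[s-\lambda,s'+\lambda]\times D$ we have $\Theta\le100(\delta^4+W)$. Therefore, on $L_0\times D$,

$$
W\le200\delta^4+100\,\mathcal K[\chi W]\le200\delta^4+800\|\chi_0\|_\infty q_0\le10^{-3}.
$$

In this range, (2.6) and (3.9) give $\Theta\ge100(W-2\delta^4)$.

On the other hand, (3.11) and (3.13) show that, for every $x\in D$,

$$
\int_{L_0}W(t,x)\,dt\ge\frac\rho4\,M([T-\rho,T+\rho])\ge\frac{\rho q_0}4 .
$$

Hence $8q_0\ge M(L_0)\ge99\,(q_0/4-8\delta^4)$. This is false for small $\delta$, and (3.14) follows.

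By the mean value theorem, (3.14) and $0\le q\le3$, there are $\sigma_1,\sigma_2\in[T,T+18\rho/q_0]$ with

$$
\rho q'(\sigma_1)\ge q_0/3,\qquad\rho q'(\sigma_2)\le q_0/6.\tag{3.15}
$$

**(v) Refocusing.** Let $t=\sigma_1$ or $\sigma_2$, and evaluate (2.1) at $(t+\pi,-y)$. Here $d(-y,w)=\pi-r$, and the terms with $k\ge1$ vanish by (H1). By (3.7), formula (3.8) applies on $[t-\rho,t+\rho]\times D$. Thus

$$
\mathcal DS_y(t+\pi,-y)=\int\frac{S_y(t+r,w)-S_y(t-r,w)}{4\pi\sin r}\,dw=\kappa A\rho\,q'(t).
$$

By (3.15), the two values differ by at least $\kappa Aq_0/6$.

Between the times $\sigma_1+\pi$ and $\sigma_2+\pi$, the function $e^*(\cdot,-y)$ changes by at most $1$, by (3.2). At each of these times, the other switches contribute at most $11\kappa A\delta^{37}$, by (2.2) and Lemma 2.2(c). So (3.1) shows that, at one of the two times $\tau'$,

$$
|e_{n+1}(\tau',-y)|\ge\kappa Aq_0/13\ge a_{n+1},
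$$

where we used $A\ge a_{n+1}^2$. Since $-y\in Z_{n+1}$ and $\tau'\in I+\pi$, the proof is complete. $\square$

## 4. Escape to infinity

*Proof of part (ii) of the Theorem.* The set $\mathcal U$ is invariant under $u_1\mapsto-u_1$, so we consider only $t\ge0$. Take $B_0\ge a_1^{3/2}$. For a datum in $\mathcal U$, define $k$ by

$$
a_k^{3/2}\le B<a_{k+1}^{3/2}.\tag{4.1}
$$

Then $B\le A_n$ for all $n\ge k$. Define two sequences of times by

$$
t_k=t_{k+1}=0,\qquad t_{n+1}=t_n+\pi-2\delta_n\quad(n\ge k+1),
$$

$$
T_k=0,\qquad T_{n+1}=T_n+\pi+5\delta_n\quad(n\ge k).
$$

They satisfy

$$
(n-k-1)\pi-\tfrac1{10}\le t_n\le T_n,\qquad T_n+5\delta_n\le(n-k)\pi+\tfrac1{10}.\tag{4.2}
$$

*No stage is activated early.* We claim that, for all $n\ge k+2$,

$$
S_n=0\ \text{ on }[0,t_n],\qquad|e_n(t_n,\cdot)|\le a_n/8\ \text{ on }X_n.\tag{4.3}
$$

Suppose that, for some $t\ge0$, every $S_l$ with $l\ge k+2$ vanishes on $[0,\min(t,t_l)]$. This holds for $t=0$. Let $n\ge k+2$ satisfy $t_n\ge t$, and let $x\in X_n$. Then

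$$
u(t,x)=e_n(t,x)=e_{n-1}(t,x)+\mathcal DS_{n-1}(t,x).
$$

By (2.11) and (4.1), the first term on the right is at most $Cna_{n-1}^2$ in absolute value.

For the second term, note that $x$ lies within $\delta_{n-1}/2$ of $-z$ for some $z\in Z_{n-1}$. Its distance from $D(z,\delta_{n-1})$ exceeds $\pi-2\delta_{n-1}=t_n-t_{n-1}$. By (2.1), the sources in this ball have not yet reached $x$. The other sites contribute at most $(2+t)\delta_{n-1}^{1/2}\le1$, by (2.2) and Lemma 2.2(b). Therefore

$$
|u(t,x)|=|e_n(t,x)|\le Cna_{n-1}^2\le a_n/8.
$$

As in Proposition 2.3, continuity extends our assumption beyond $t$. It therefore holds for all $t$, which proves (4.3).

*Every stage is activated on time.* We show by induction that, for each $n\ge k$, there are $z_n\in Z_n$ and $\tau_n\in[t_n,T_n]$ with

$$
|e_n(\tau_n,z_n)|\ge a_n.\tag{4.4}
$$

For $n=k$, take $\tau_k=0$ and $z_k=(-1)^{k-1}p$. Then $|e_k(0,z_k)|=|u_0(z_k)|>B^{2/3}\ge a_k$.

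Assume (4.4) for some $n\ge k$. We apply Proposition 3.1 with $t'=t_n$, $\tau=\tau_n$ and $z=z_n$. The conditions on $I$ follow from (4.2).

For $n\ge k+2$, hypotheses (H1) and (H3) follow from (4.3) and (4.4). For $n=k$ and $n=k+1$, we have $t_n=0$, so (H1) is automatic. In these two cases (H3) holds because $|u_0|\le CB\le A_k/4$.

It remains to check (H2). The interval $I$ ends by the time $(n-k)\pi+\frac1{10}$. By (4.2) and (4.3), the stages $l\ge n+2$ are inactive until after that time. Stage $n+1$ cannot influence $X_n$ before the time

$$
t_{n+1}+\pi-\tfrac15>(n-k)\pi+\tfrac1{10}.
$$

So (H2) follows from (2.9).

Proposition 3.1 now gives (4.4) for $n+1$, with $\tau_{n+1}\in[t_n+\pi,\,T_n+\pi+5\delta_n]\subset[t_{n+1},T_{n+1}]$.

*The lower bound.* For each $n\ge k$,

$$
\sup_{t_n\le t\le T_n}\|u(t)\|_\infty\ge a_n/4.\tag{4.5}
$$

Indeed, otherwise $S_n$ would vanish up to time $\tau_n$. Then (H2) would give $u(\tau_n,z_n)=e_n(\tau_n,z_n)$, contradicting (4.4).

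Let $t\ge0$ and put $B(t)=\max(2,\|\vec u(t)\|_{\mathcal H^2})$. Choose $n\ge k$ with $|t-(n-k)\pi|\le\pi/2$. By (4.2), every point of $[t_n,T_n]$ is within distance $5$ of $t$. Applying Proposition 2.3 five times and using (4.5), we get

$$
a_n\le C\,B(t)^{C_1^5}.
$$

On the other hand, (4.1) gives

$$
\log a_n=2000^{\,n-k}\log a_k\ge2000^{\,t/\pi-1/2}\,\frac{\log B}{3000}.
$$

Since $2000^{1/\pi}>e^2$, there is $c_*>0$, independent of the datum and of $g$, such that

$$
\log B(t)\ge c_*e^{2t}\log B.
$$

Finally, enlarge $B_0$ so that $B_0^{c_*}>2$. Then $B(t)=\|\vec u(t)\|_{\mathcal H^2}$, and (1.3) follows. $\square$
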